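\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Analytic twists for arbitrary Fuchsian groups]
{Analytic twists of $\rm GL_2\times GL_2$ automorphic forms for arbitrary Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be holomorphic or Maass cusp forms for two cofinite Fuchsian groups, which need not be arithmetic or commensurable. We prove a power saving in the sum
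\[
\sum_{X<n\le 2X}\lambda_f(n)\overline{\lambda_g(n+r)}\,
e\left(\alpha n+t\varphi\left(\frac nX\right)\right)
\]
for $X^{\varepsilon}\le t\le X^{1-\varepsilon}$, uniformly in $\alpha\in\R$ and $|r|\le X^{1-\varepsilon}$. Here $\varphi$ is any real analytic function which is not a linear combination of $1$, $x$ and $\sqrt x$, and this condition cannot be weakened. As an application, the analytic twists of a single cusp form for any such group have a power saving for $t\le X^{2-\varepsilon}$. In place of the $\delta$-method, the proof uses a spectral gap for averages of unitary operators, obtained from iterated commutators.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Many questions about automorphic forms reduce to finding cancellation in a sum
\[
\sum_{X<n\le 2X}a_n\,e\left(t\varphi\left(\frac nX\right)\right),\qquad e(x)=e^{2\pi ix},
\]
where $a_n$ is built from Fourier coefficients and has bounded mean square. The basic problem is to determine how large $t$ may be if the sum is to be $O(X^{1-\delta})$. When $a_n=\lambda_f(n)$ comes from one cusp form, Wilton's bound for additive twists allows $t\le X^{1-\varepsilon}$. For the modular group, the method of Jutila \cite{Ju} reaches $t\le X^{3/2-\varepsilon}$ (see also \cite{AHLQ}), and Holowinsky, Munshi and Qi \cite{HMQ} replaced $3/2$ by $1.63651\ldots$ for monomial and logarithmic phases.

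The products $a_n=\lambda_f(n)\lambda_g(n)$ are harder. For forms of level one, Huang, Sun and Zhang \cite{HSZ} obtained the bound $t^{2/5}X^{3/4+\varepsilon}$ for $t^{8/5}<X<t^{12/5}$, when $\varphi$ is a multiple of $\log x$ or of $x^\beta$ with $\beta\in(0,1)\setminus\{1/2,3/4\}$. This gives cancellation up to $t=X^{5/8-\varepsilon}$. Dasgupta, Leung and Young \cite{DLY} reached $X^{3/4-\varepsilon}$ when $f=g$ by using the symmetric square lift. The Weyl bound of Blomer, Jana and Nelson \cite{BJN} gives the same range when $\varphi$ is the logarithm.

These results concern congruence groups, and their proofs use arithmetic. If $f$ and $g$ belong to the same general Fuchsian group, the mean square estimates of Good \cite{Go} and of Bernstein and Reznikov \cite{BR} for the Rankin--Selberg series lead to the bound $X^{1/2}t^{1+\varepsilon}$ for the smoothed sum, apart from polar terms. This is trivial once $t\ge X^{1/2}$. If the two groups are incommensurable, there is no Rankin--Selberg integral at all. The untwisted sum is then a problem about the joint distribution of two horocycles, which Lindenstrauss, Mohammadi and Wang \cite{LMW} studied for groups with algebraic entries. We know of no earlier power saving for the twisted sum in this case.

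In this paper we show that no arithmetic, and no relation between the two groups, is needed for cancellation up to $t=X^{1-\varepsilon}$. By a \emph{lattice} we mean a discrete subgroup of $\mathrm{SL}_2(\R)$ of finite covolume which contains $-I$ and has a cusp of width one at $\infty$. By a \emph{cusp form} we mean either a Maass cusp form of weight zero, or a holomorphic cusp form of any positive real weight with a unitary multiplier system that is trivial on translations. The coefficients $\lambda_f(n)$ are normalized in Section \ref{sec:forms}.

\begin{theorem}\label{thm:main}
Let $f$ and $g$ be cusp forms for lattices $\Gamma_1$ and $\Gamma_2$. Let $\varphi:(0,\infty)\to\R$ be real analytic and not a linear combination of $1$, $x$ and $\sqrt x$. For every $\varepsilon>0$ there is $\delta=\delta(\Gamma_1,\Gamma_2,\varphi,\varepsilon)>0$ such that
\begin{equation}\label{eq:main}
\sum_{n\in I}\lambda_f(n)\overline{\lambda_g(n+r)}\,
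e\left(\alpha n+t\varphi\left(\frac nX\right)\right)\ll_{f,g,\varphi,\varepsilon}X^{1-\delta}
\end{equation}
for all intervals $I\subset[X,2X]$, all $\alpha\in\R$, all integers $|r|\le X^{1-\varepsilon}$ and all $X^{\varepsilon}\le|t|\le X^{1-\varepsilon}$.
\end{theorem}

\begin{remark}
The theorem is false for every excluded phase $\varphi(x)=a+bx+c\sqrt x$. Take $f=g=\sum_{m\ge1}\chi_{-4}(m)\,m\,e(m^2z)$, a cusp form of weight $3/2$, and let $r=0$, $\alpha=-bt/X$ and $ct/\sqrt X\in\mathbb Z$. All terms then have the same argument, and the sum over $[X,2X]$ has order $X$. The complex conjugate in \eqref{eq:main} is only for convenience, since $\overline{g(-\bar z)}$ is again a cusp form for a lattice.
\end{remark}

For power phases we obtain the following. The corresponding range in \cite{HSZ}, for the modular group and $\alpha=0$, is $5/12<\beta<5/8$, $\beta\ne1/2$.

\begin{corollary}\label{cor:power}
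Let $f$ and $g$ be as in Theorem \ref{thm:main}. Let $b\ne0$ be real and $0<\beta<1$, $\beta\neq1/2$. There is $\delta>0$ such that, uniformly in $\alpha\in\R$,
\[
\sum_{n\le X}\lambda_f(n)\overline{\lambda_g(n)}\,e(\alpha n+bn^{\beta})\ll X^{1-\delta}.
\]
\end{corollary}

The uniformity in the shift $r$ gives a result for a single form.

\begin{corollary}\label{cor:single}
Let $f$ be a cusp form for any lattice. Let $\varphi:(0,\infty)\to\R$ be real analytic and not a linear combination of $1$, $x$, $x^{3/2}$ and $x^2$. For every $\varepsilon>0$ there is $\delta>0$ such that
\[
\sum_{n\in I}\lambda_f(n)\,e\left(\alpha n+t\varphi\left(\frac nX\right)\right)\ll X^{1-\delta}
\]
for all intervals $I\subset[X,2X]$, all $\alpha\in\R$ and all $|t|\le X^{2-\varepsilon}$.
\end{corollary}

For example, for every lattice the sums of $\lambda_f(n)n^{it}$ have a power saving as soon as their length exceeds $|t|^{1/2+\varepsilon}$. This is the analogue of the Burgess range.

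\begin{remark}
What we gain is the range of $t$ and the generality of the groups. The exponent $\delta$ is very small and we have not computed it. Theorem \ref{thm:main} therefore does not improve the explicit savings in \cite{HSZ,DLY,BJN} where those apply. Our method stops at $t=X$. It also does not lower the error term $O(X^{2/3})$ in the Rankin--Selberg asymptotic for a general lattice \cite{Go}.
\end{remark}

Several ideas in the proof come from earlier work. Cutting a sum into pieces and comparing the pieces that nearly coincide is a theme of \cite{BI,Ju}. We treat automorphic forms microlocally, in the spirit of Nelson and Venkatesh \cite{NV}, and we combine differencing with equidistribution, as Venkatesh does in \cite{Ve}. The use of commutators of elements near the identity is borrowed from the study of random walks on Lie groups; see \cite{Do} and, for spectral gaps near the identity, \cite{BIS}. Here it is applied to quantized Hamiltonian flows, which in general generate an infinite-dimensional group.

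Section \ref{sec:outline} describes the argument, and Section \ref{sec:prelim} collects what we need about cusp forms, horocycles and pseudodifferential operators. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, apart from one proposition whose proof occupies Section \ref{sec:gap}. The corollaries are deduced in Section \ref{sec:cor}.

\medskip
\noindent\textbf{Notation.} We fix $0<\varepsilon<1/2$ and let $X$ be large. Implied constants may depend on the forms, on $\varphi$ and $\varepsilon$, and on fixed cutoff functions and exponents. A quantity is \emph{small} if it is $O(X^{-\tau})$ for some fixed $\tau>0$, and \emph{negligible} if this holds for every $\tau$. Norms and inner products are those of $L^2(\R)$. The letter $\omega$ denotes a complex number of modulus one, which may vary from line to line.

\section{Outline of the proof}\label{sec:outline}

Take $r=\alpha=0$, and suppose that the sum in \eqref{eq:main} is nearly as large as $X$. We cut the circle into arcs of length $t/X$ and magnify each arc to unit length. On the arc at $x$, the generating functions of $\lambda_f(n)$ and $\lambda_g(n)$, $n\asymp X$, become bounded functions $u_x^f$ and $u_x^g$ of frequency about $t$. The twist becomes a unitary operator $U$ which is the same for all arcs. By Parseval's identity, $\langle Uu_x^f,u_x^g\rangle$ is large for many $x$.

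Up to a scalar, automorphy makes $u_x^f$ depend only on a point of $\Gamma_1\backslash\mathrm{SL}_2(\R)$, and $u_x^g$ only on a point of $\Gamma_2\backslash\mathrm{SL}_2(\R)$. There are $X/t\ge X^{\varepsilon}$ arcs, so many of them give nearby points in both spaces. Their functions differ by M\"obius maps close to the identity. The Cauchy--Schwarz inequality now removes $g$. It leaves one arc on which
\[
\langle Wu_x^f,u_x^f\rangle\ \text{ is large},\qquad W=U^{-1}k_2^{-1}Uk_1,
\]
with $k_1,k_2$ close to the identity. The operator $W$ quantizes a Hamiltonian flow run for a short time.

Next we cut this arc into shorter arcs and apply automorphy again. We obtain one function $v$ which correlates with its images under a family of flows, with Hamiltonians
\[
\theta F\big((cy+d)^2\xi\big).
\]
Here $\theta$ is small, $\xi$ is the normalized frequency, and $(c,d)$ is well spread in the plane.

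Two further applications of the Cauchy--Schwarz inequality replace these flows by commutators. This replaces the Hamiltonians by Poisson brackets, which are smaller by a factor $\theta$. After a bounded number of such steps the flows are too short to move a wave packet, and each acts as multiplication by an oscillating function on phase space. The hypothesis on $\varphi$ ensures that the iterated brackets do not vanish. These functions therefore cancel on average, which gives a contradiction.

\section{Preliminaries}\label{sec:prelim}

\subsection{Holomorphic and Maass cusp forms}\label{sec:forms}

Let $\Gamma$ be a lattice. If $f$ is holomorphic of weight $\kappa$, write
\[
f(z)=\sum_{n\ge1}\lambda_f(n)n^{(\kappa-1)/2}e(nz),\qquad \mu=\frac{\kappa-1}2,
\]
and put $\lambda_f(n)=0$ for $n<0$. If $f$ is a Maass form of eigenvalue $s(1-s)$ with $\operatorname{Re}s\ge1/2$, write
\[
f(x+iy)=\sqrt y\sum_{n\ne0}\lambda_f(n)K_{s-1/2}(2\pi|n|y)e(nx),\qquad \mu=\frac12-s,
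\]
and put $\kappa=0$. We use only two properties of $f$.

First, $y^{\kappa/2}|f(x+iy)|$ is bounded. This gives $\sum_{0<|n|\le X}|\lambda_f(n)|^2\ll X$ and Wilton's bound
\begin{equation}\label{eq:wilton}
\sum_n\lambda_f(n)V\left(\frac nX\right)e(nx)\ll X^{1/2}\|V\|_{C^2},
\end{equation}
uniformly in $x$, for $V$ supported in a fixed compact subset of $(0,\infty)$. To obtain \eqref{eq:wilton}, one convolves $f(x+iy_0/X)$ with a kernel of bounded $L^1$-norm. In the Maass case the constant $y_0$ is taken so large that the Bessel function has no zero in the relevant range.

Second, the periodic distribution $D(x)=\sum_{n\ne0}\lambda_f(n)|n|^{\mu}e(nx)$ satisfies
\begin{equation}\label{eq:auto}
\gamma'(x)^{1/2+\mu}D(\gamma x)=\omega D(x)\qquad(\gamma\in\Gamma)
\end{equation}
on any interval that avoids the pole of $\gamma$, with $\omega$ constant on the interval. For holomorphic $f$ this follows by letting $y\to0$ in the transformation law. For a Maass form, $D$ is a multiple of the restriction to $\R$ of Helgason's boundary distribution, and \eqref{eq:auto} follows from the uniqueness of that distribution; see \cite{Ot} and \cite[Chapter II]{LZ}.

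\subsection{Horocycles}

Let $G=\mathrm{SL}_2(\R)$ and $B_\rho=\{k\in G:\|k-I\|\le\rho\}$. Let $m_{x,L}\in G$ be the upper triangular matrix with positive diagonal which acts by $y\mapsto x+y/L$. For $z\in\Gamma\backslash G$ let $\hgt(z)$ be the invariant height of its base point, which is large exactly when $z$ lies far out in a cusp \cite[\S2.6]{Iw}.

\begin{lemma}\label{lem:cover}
Let $1\le L\le X$, $0<\rho<1$ and $H\ge1$.
\begin{enumerate}
\item The horocycle $\{\Gamma m_{x,L}:x\in\R\}$ is covered by $O(\rho^{-3}\log X)$ sets $zB_\rho$.
\item The set of $x\in[0,1]$ with $\hgt(\Gamma m_{x,L})>H$ has measure $O(1/H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The horocycle lies at height $O(X)$. For (1), use a grid of spacing $\asymp\rho$ in the Iwasawa coordinates of a Siegel set at each cusp, with the height measured logarithmically. For (2) we may assume that $H$ is large. The region of height greater than $H$ consists of a half-plane and of discs of diameter $1/(c^2H)$. Modulo translations, $O(C^2)$ of these discs have $c\le C$ \cite[\S2.6]{Iw}. A disc meets the line $y=1/L$ only if $c\le(L/H)^{1/2}$, and then in length $O(c^{-1}(LH)^{-1/2})$. Summing these lengths gives (2).
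\end{proof}

\begin{lemma}\label{lem:spread}
There is $C_0=C_0(\Gamma)\ge2$ with the following property. Let $0<\sigma<1/2$, $L\ge\sigma^{-C_0}$, and $z,z_1\in\Gamma\backslash G$ with $\hgt(z)\le1/\sigma$. If $J\subset[-2,2]$ is an interval of length $\sigma$, then the set of $x\in J$ with $zm_{x,L}\in z_1B_\sigma$ has measure $O(\sigma^4)$.
\end{lemma}

\begin{proof}
Call the measure $\mathfrak m$. If $b\in B_\sigma$ is lower triangular, then $m_{0,L}^{-1}bm_{0,L}\in B_{O(\sigma)}$. So $zm_{x,1}b\,m_{0,L}\in z_1B_{O(\sigma)}$ for each $x$ that is counted. Take a smooth majorant on $G$ of the set $\{m_{x,1}:x\in J\}B_\sigma$, and push it forward under $k\mapsto zk$ to a function $\psi_0$ on $\Gamma\backslash G$. Take also a smooth majorant $\psi_1$ of $z_1B_{O(\sigma)}$. We can arrange that both functions have integral $O(\sigma^3)$ and, since $\hgt(z)\le1/\sigma$, Sobolev norms $\sigma^{-O(1)}$. Exponential mixing of the geodesic flow \cite[\S2.4]{KM} gives, for some $\tau=\tau(\Gamma)>0$,
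\[
\sigma^2\mathfrak m\ll\int_{\Gamma\backslash G}\psi_0(z')\psi_1(z'm_{0,L})\,dz'\ll\sigma^6+\sigma^{-O(1)}L^{-\tau}.\qedhere
\]
\end{proof}

\subsection{Quantized flows}

A \emph{symbol} is a smooth function $a(y,\xi)$ on $\R^2$ with all derivatives bounded. For symbols, $a=O(\theta)$ means that $a$ and each of its derivatives is $O(\theta)$. Let $h\ge1/X$ be small and put $\mathbf D=(2\pi i)^{-1}\partial_y$. Let $\Op(a)=a^{w}(y,h\mathbf D)$ be the Weyl quantization, and write $\{a,b\}=a_\xi b_y-a_yb_\xi$. We need two standard facts \cite[Theorems 4.18 and 4.23]{Zw}. For an absolute constant $n_0$,
\begin{equation}\label{eq:CV}
\|\Op(a)\|\ll\sum_{|\nu|\le n_0}h^{|\nu|/2}\sup|\partial^\nu a|.
\end{equation}
Moreover $\Op(a)\Op(b)=\Op(a\#b)$, where $a\#b$ has an asymptotic expansion
\begin{equation}\label{eq:moyal}
a\#b\sim ab+\frac h{4\pi i}\{a,b\}+\cdots
\end{equation}
in powers of $h$. Each coefficient is a bilinear expression in the derivatives of $a$ and $b$, and each seminorm of a remainder is bounded in terms of finitely many seminorms of $a$ and $b$. The same holds if $a$ has polynomial growth and $b$ has compact support.

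Thus $[a,b]=2\pi ih^{-1}(a\#b-b\#a)$ is a Lie bracket on real symbols, and $[a,b]=\{a,b\}+O(h)$ when $a,b=O(1)$. For a real symbol $p$ define the unitary operator
\[
\cE(p)=\exp\big(2\pi ih^{-1}\Op(p)\big).
\]
Let $\cK\subset\R^2$ be compact. The words ``near $\cK$'' mean on a neighbourhood of $\cK$ that does not depend on $X$. We say that $u$ is \emph{localized in} $\cK$ if $\|u\|\ll1$ and $\Op(a)u$ is negligible for every symbol $a=O(1)$ that vanishes near $\cK$.

\begin{lemma}\label{lem:calculus}
Let $p_1,p_2,\ldots$ be small real symbols, and let $u$ be localized in $\cK$.
\begin{enumerate}
\item Any fixed word in the operators $\cE(p_i)^{\pm1}$ equals $\cE(p)+O(X^{-10})$. Here $p$ is a sufficiently long partial sum of the Baker--Campbell--Hausdorff series of the word, formed with the bracket $[\,\cdot\,,\cdot\,]$.
\item $\cE(p_1)u$ is localized in $\cK$. If $p_1=p_2$ near $\cK$, then $\cE(p_1)u-\cE(p_2)u$ is negligible.
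\item Let $q$ be a polynomial of bounded degree in $y,\xi$ whose coefficients are small real symbols. Let $W_s$ be a unitary group whose generator agrees with $2\pi ih^{-1}\Op(q)$ on Schwartz functions. If $\chi_0\in C_c^\infty(\R^2)$ is real and equals $1$ near $\cK$, then $W_1u-\cE(\chi_0q)u$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ad_pa=[p,a]$. Taylor's formula and unitarity give
\begin{equation}\label{eq:taylor}
\cE(p)\Op(a)\cE(-p)=\sum_{i<n}\frac1{i!}\Op(\ad_p^ia)+O\big(\|\Op(\ad_p^na)\|\big).
\end{equation}
If $p$ is small, each further bracket gains a fixed power of $X$.

For (1), replace every $p_i$ by $sp_i$, where $0\le s\le1$. Let $\Phi(s)$ be the resulting word and $\Phi_0(s)=\cE(p(s))$. The operators $\dot\Phi\Phi^{-1}$ and $\dot\Phi_0\Phi_0^{-1}$ are sums or integrals of conjugates of $2\pi ih^{-1}\Op(p_i)$ and $2\pi ih^{-1}\Op(\dot p)$. Expand them by \eqref{eq:taylor}. The expansions agree up to the order of truncation, because they agree in the free Lie algebra. For a long enough partial sum we get $\frac d{ds}(\Phi_0^{-1}\Phi)=O(X^{-10})$, which proves (1).

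If $a$ vanishes near $\cK$, then $\ad_{p_1}^ia$ is negligible near $\cK$ by \eqref{eq:moyal}. So the first claim of (2) follows from \eqref{eq:taylor}. The second follows on differentiating $\cE(-sp_1)\cE(sp_2)u$.

For (3), choose $\chi_1\in C_c^\infty(\R^2)$ equal to $1$ near $\cK$. Then $\Op(\chi_1)\cE(s\chi_0q)u$ is a Schwartz function, and by (2) it differs negligibly from $\cE(s\chi_0q)u$. We have
\[
\frac d{ds}W_{-s}\Op(\chi_1)\cE(s\chi_0q)u
=\frac{2\pi i}hW_{-s}\Op\big(\chi_1\#(\chi_0q)-q\#\chi_1\big)\cE(s\chi_0q)u .
\]
The symbol on the right is negligible near $\cK$, so this derivative is negligible.
\end{proof}

For $k\in G$ put $R(k)u(y)=k'(y)^{1/2}u(ky)$. These operators are unitary, and $R(k)R(l)=R(lk)$. An element $k$ near the identity is the time-one map of a vector field $Y(y)\partial_y$, where $Y$ is a real polynomial of degree at most two. Lemma \ref{lem:calculus}(3) applies to $W_1=R(k)$ with $q=Y(y)\xi$ when $Y$ is small. The time-one map of the vector field $\{q,\cdot\,\}$ is
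\begin{equation}\label{eq:lift}
\tilde k(y,\xi)=\big(ky,(cy+d)^2\xi\big),
\end{equation}
where $(c,d)$ is the bottom row of $k$. This map preserves Poisson brackets.

\subsection{Local pieces of a cusp form}

Fix $\chi\in C_c^\infty(\R)$ and $V\in C_c^\infty(0,\infty)$. For a cusp form $f$ for $\Gamma$ define
\[
\phi^f_{x,L}(y)=X^{-1/2}\sum_n\lambda_f(n)V\left(\frac nX\right)e\left(n\left(x+\frac yL\right)\right),
\qquad u^f_{x,L}=\chi\phi^f_{x,L}.
\]

\begin{lemma}\label{lem:pieces}
Let $L\ge1$ and $h=L/X\le\rho$, with $\rho$ small.
\begin{enumerate}
\item $\phi^f_{x,L}(y)\ll1$, and $u^f_{x,L}$ is localized in $\supp\chi\times\supp V$.
\item If $m_{\tilde x,L}\in\Gamma m_{x,L}k$ with $k\in B_{O(\rho)}$, then $\|u^f_{\tilde x,L}-\omega R(k)u^f_{x,L}\|\ll\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound in (1) is \eqref{eq:wilton}. The localization holds for each function $\chi(y)e(ny/L)$ with $n/X\in\supp V$ by repeated integration by parts, and hence for the sum.

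For (2) put $D_x(y)=X^{-1/2-\mu}D(x+y/L)$ and $V_0(\xi)=\xi^{-\mu}V(\xi)$. Then
\[
\phi^f_{\tilde x,L}(y)=\int D_{\tilde x}(y+hs)\widehat{V_0}(s)\,ds,
\]
and \eqref{eq:auto} gives $D_{\tilde x}(y)=\omega k'(y)^{1/2+\mu}D_x(ky)$ for bounded $y$. Since the coefficients of $D$ grow polynomially, we may change the test function by a Schwartz function whose seminorms are bounded by a sufficiently negative power of $X$. In particular we may cut it off smoothly to $|s|\le h^{-1/10}$.

Now substitute $k(y+hs)=ky+hs_1$, so that $s=s_1/k'(y)+O(hs_1^2)$, and expand in powers of $h$. Up to an admissible error, the new test function is
\[
k'(y)^{\mu-1/2}\widehat{V_0}\big(s_1/k'(y)\big)
\]
plus finitely many terms $O(h)s_1^i\widehat{V_0}^{(j)}(s_1/k'(y))$. This is the Fourier transform of a function $V_1$, supported in a fixed compact subset of $(0,\infty)$, with $\|V_1-V_0\|_{C^2}\ll\rho$. Applying \eqref{eq:wilton} to $\xi^\mu(V_1-V_0)$ gives
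\[
\phi^f_{\tilde x,L}(y)=\omega\phi^f_{x,L}(ky)+O(\rho)
\]
for bounded $y$. As $k'(y)^{1/2}\chi(ky)=\chi(y)+O(\rho)$, the claim follows.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{First reductions}

We may assume that $t>0$. Fix $V\in C_c^\infty(1/2,3)$ equal to $1$ on $[1,2]$. Detecting the condition $n\in I$ by additive characters changes $\alpha$ and costs a factor $\log X$. It is therefore enough to bound
\[
S=\sum_n\lambda_f(n)\overline{\lambda_g(n+r)}\,
e\left(\alpha n+t\varphi\left(\frac nX\right)\right)V\left(\frac nX\right).
\]
We suppose that $|S|\ge\eta X$, where $\eta=X^{-\delta}$, and derive a contradiction for large $X$. The exponent $\delta$ is chosen last, and is small compared with every other exponent below.

Call a real analytic function $F$ on $(0,\infty)$ \emph{admissible} if $\xi F'(\xi)$ is neither constant nor a constant multiple of $\sqrt\xi$. Consider the compact family
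\begin{equation}\label{eq:family}
\mathcal F=\big\{a\xi+b\,\xi(y-\varphi'(\xi))^2:\ \max(|a|,|b|)=1,\ |y|\le1\big\}.
\end{equation}
A member of $\mathcal F$ can fail to be admissible only if $\xi(y-\varphi')^2$ lies in
\[
\mathcal N_1=\operatorname{span}(1,\xi,\log\xi)\qquad\text{or}\qquad
\mathcal N_2=\operatorname{span}(1,\xi,\sqrt\xi).
\]
Suppose that two distinct real values of $y$ give elements of the same $\mathcal N_i$. Then both $\xi\varphi'$ and $(\xi\varphi')^2/\xi$ lie in $\mathcal N_i$. Letting $\xi\to0$ shows that $\xi\varphi'$ is a linear combination of $\xi$ and $\sqrt\xi$, contrary to our hypothesis. So there are at most two exceptional values of $y$. Adding a linear function to $\varphi$ translates them, and is compensated by a change of $\alpha$. We may thus assume that every member of $\mathcal F$ is admissible.

Let $C_0$ be valid in Lemma \ref{lem:spread} for both $\Gamma_1$ and $\Gamma_2$, and put
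\[
L=X/t,\qquad h=1/t,\qquad\rho=X^{-\varepsilon/(10C_0)},\qquad\cK=[-1,1]\times[1/2,3].
\]
Then $L\ge\rho^{-6C_0}$, $h\le\rho$ and $|r|/X\le\rho$. Fix a real $\chi_0\in C_c^\infty((-2,2)\times(1/4,4))$ equal to $1$ near $\cK$.

\subsection{Dissecting the circle}

Choose a real $\varphi_0\in C_c^\infty(\R)$ equal to $\varphi$ on $[1/4,4]$, and define the unitary operator
\[
U=e(ry/L)\,e\big(t\varphi_0(h\mathbf D)\big).
\]
Let $\chi\in C_c^\infty(-1,1)$ be nonnegative with $\int\chi^2=1$, and form $u_x^f=u^f_{x,L}$ with $\chi$ and $V$. Form $\phi^g_{x-\alpha,L}$ with a weight equal to $1$ on $[1/4,4]$. Integrating first over $x$ and then over $y$, we find
\[
\int_0^1e(rx)\int_\R(Uu_x^f)(y)\,\overline{\phi^g_{x-\alpha,L}(y)}\,dy\,dx
=e(r\alpha)\widehat\chi(0)\frac SX .
\]
By integration by parts, the convolution kernel of $e(t\varphi_0(h\mathbf D))$ is negligible and rapidly decaying for $|y|\ge1+\max|\varphi_0'|$. So we may replace $\phi^g_{x-\alpha,L}$ by $u_x^g=u^g_{x-\alpha,L}$, formed with a cutoff equal to $1$ for $|y|\le2+\max|\varphi_0'|$. Hence
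\[
\int_0^1|\langle Uu_x^f,u_x^g\rangle|\,dx\gg\eta .
\]
The integrand is bounded. Using Lemma \ref{lem:cover}(2), we obtain a set $\mathcal X\subset[0,1]$ of measure $\gg\eta$ on which
\begin{equation}\label{eq:goodx}
|\langle Uu_x^f,u_x^g\rangle|\gg\eta,\qquad\hgt(\Gamma_1m_{x,L})\le\eta^{-2}.
\end{equation}

\subsection{Cauchy--Schwarz and the removal of $g$}

Let $\bar n(s)\in G$ be the lower unipotent matrix acting by $y\mapsto y/(1-sy)$. Cover the horocycles in $\Gamma_1\backslash G$ and $\Gamma_2\backslash G$ by sets $zB_\rho$ as in Lemma \ref{lem:cover}(1). In $\Gamma_2\backslash G$ we subdivide further. Write the elements of $B_\rho$ as $b\,\bar n(s)$ with $b$ upper triangular, and divide the range of $b$ into $O(\rho^{-10})$ parts of diameter $\rho^6$. Altogether there are $O(\rho^{-16}\log^2X)$ pairs of cells. So there is a set $\mathcal X_1\subset\mathcal X$ of measure
\begin{equation}\label{eq:X1}
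\gg\eta\rho^{16}(\log X)^{-2}
\end{equation}
on which the points $\Gamma_1m_{x,L}$ lie in one cell and the points $\Gamma_2m_{x-\alpha,L}$ lie in one cell.

Fix $x_1\in\mathcal X_1$. For $x\in\mathcal X_1$ we can write
\[
\Gamma_2m_{x-\alpha,L}=\Gamma_2m_{x_1-\alpha,L}\,l_x,\qquad
l_x\in\bar n(s_x)B_{O(\rho^6)},\quad s_x\ll\rho .
\]
By Lemma \ref{lem:pieces}(2) and \eqref{eq:goodx}, each vector $R(l_x)^{-1}Uu_x^f$ has inner product of modulus $\gg\eta$ with the single vector $u^g_{x_1}$. The Cauchy--Schwarz inequality shows that the mean of
\[
\big|\langle R(l_{\tilde x})^{-1}Uu^f_{\tilde x},\,R(l_x)^{-1}Uu_x^f\rangle\big|
\]
over $x,\tilde x\in\mathcal X_1$ is $\gg\eta^2$.

For fixed $x$, the condition $|s_{\tilde x}-s_x|\le\rho^5$ confines $\Gamma_2m_{\tilde x-\alpha,L}$ to $O(1/\rho)$ sets $zB_{\rho^6}$. By Lemma \ref{lem:spread} with $\sigma=\rho^6$, summed over intervals $J$, such $\tilde x$ have measure $O(\rho^{17})$. By \eqref{eq:X1} these pairs contribute $o(\eta^2)$ to the mean. We may therefore fix a pair $x,\tilde x$ for which the inner product is $\gg\eta^2$ and $s=s_{\tilde x}-s_x$ satisfies $\rho^5\le|s|\ll\rho$.

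Put $k_2=l_x^{-1}l_{\tilde x}\in\bar n(s)B_{O(\rho^6)}$ and $u=u_x^f$. Lemma \ref{lem:pieces}(2) gives $u^f_{\tilde x}=\omega R(k_1)u+O(\rho)$ for some $k_1\in B_{O(\rho)}$. Thus
\begin{equation}\label{eq:W}
\big|\langle U^{-1}R(k_2)^{-1}UR(k_1)u,u\rangle\big|\gg\eta^2 .
\end{equation}

Let $Y_1,Y_2$ be the polynomials attached to $k_1,k_2$. Coefficientwise we have $Y_1=O(\rho)$ and $Y_2=s(y^2+O(\rho))$. The identities
\[
U^{-1}yU=y-\varphi_0'(h\mathbf D),\qquad U^{-1}h\mathbf D\,U=h\mathbf D+r/X,\qquad
\Op(y^2\xi)=y\,h\mathbf D\,y
\]
give the exact formula
\[
U^{-1}\Op\big(Y_2(y)\xi\big)U=\Op\big(Y_2(y-\varphi_0'(\xi))(\xi+r/X)\big).
\]
Apply Lemma \ref{lem:calculus}(3) first to $R(k_1)$ and then to $U^{-1}R(k_2)^{-1}U$, and combine the two resulting operators by Lemma \ref{lem:calculus}(1). Let $\theta_1$ be the largest of $|s|$ and the moduli of the coefficients of $Y_1$, so that $\rho^5\le\theta_1\ll\rho$. Then \eqref{eq:W} becomes
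\begin{equation}\label{eq:p}
|\langle\cE(p)u,u\rangle|\gg\eta^2,\qquad
p=\theta_1\Big(\chi_0\cdot\big(A(y)\xi+B\,\xi(y-\varphi'(\xi))^2\big)+O(\rho)\Big).
\end{equation}
Here $A=Y_1/\theta_1$ and $B=-s/\theta_1$. The largest modulus among $B$ and the coefficients of $A$ is $1$.

\subsection{A second dissection}

For $w=(c,d)$ in the disc $\mathcal D$ of radius $1/10$ about $(0,1)$, and for $|y|<2$, $\xi>0$, put
\[
F_w(y,\xi)=F\big((cy+d)^2\xi\big).
\]
We write $\E$ for expectation. The following estimate is proved in Section \ref{sec:gap}.

\begin{proposition}\label{prop:gap}
Let $N\ge2$ be an integer, and let $\mathcal F$ be a compact set of admissible functions in a finite-dimensional space of real analytic functions. There are constants $0<c_1\le1\le C_1$, depending only on $N$ and $\mathcal F$, with the following property.

Let $F\in\mathcal F$, $K\ge1$ and $0<\theta,h\le\sigma$, where $\sigma$ is small, $h\ge1/X$ and $T=\theta^N/h\ge1$. Let $(w,p)$ be a random pair with $|w-(0,1)|\le1/20$ and $p=O(\theta)$ a real symbol. Suppose that
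\[
p=\theta\big(F_w+O(\sigma)\big)\quad\text{near }\cK,
\]
and that $w$ lies in any given disc of radius $\sigma$ with probability at most $K\sigma^2$. Then for $v$ localized in $\cK$,
\[
\big(\E\,|\langle\cE(p)v,v\rangle|\big)^{4^N}\ll K^{C_1}T^{-c_1}+T^{C_1}\sigma^{1/2}.
\]
\end{proposition}

Take $N=\lceil20C_0/\varepsilon\rceil+1$ and the family \eqref{eq:family}, and set
\[
\sigma=\rho^{1/N},\qquad T_0=\sigma^{-1/(4C_1)},\qquad\rho_2=T_0^{-c_1/(8C_1)}.
\]
These are fixed powers of $X$ which do not depend on $\delta$. Next set
\[
\theta_2=\left(\frac{T_0}{\theta_1t}\right)^{1/(N-1)},\qquad M=\frac{\theta_2}{\theta_1},\qquad h_2=hM,
\]
so that $\theta_2^N/h_2=T_0$. Since $X^{3\varepsilon/4}\le\theta_1t\le X$ and $1\le T_0\le X^{\varepsilon/4}$, we have
\begin{equation}\label{eq:params}
\rho^{1/2}\le\theta_2\le\sigma^2,\qquad h_2\le\sigma^2,\qquad M\ge\sigma^{-2C_0}.
\end{equation}

Let $\chi_{y_0}$ denote multiplication by $\chi(M(y-y_0))$. Plancherel's formula gives
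\[
\int_\R\chi_{y_0}\cE(p)\chi_{y_0}\,M\,dy_0=\int_\R|\widehat\chi(\zeta)|^2e(-\zeta My)\,\cE(p)\,e(\zeta My)\,d\zeta .
\]
The conjugation on the right replaces $p(y,\xi)$ by $p(y,\xi+hM\zeta)$. By \eqref{eq:CV} it changes $\cE(p)$ by $O(\theta_1M|\zeta|)$ in norm. So both sides equal $\cE(p)+O(\theta_2)$.

Insert this in \eqref{eq:p}, and for each $y_0$ change the variable $y$ to $y_0+y/M$. The function $\chi_{y_0}u$ becomes $\chi(y_0)v_{y_0}+O(1/M)$, where
\[
v_{y_0}=u^f_{x+y_0/L,\,LM}.
\]
From now on all operators are quantized with $h_2$ in place of $h$. Then $\cE(p)$ becomes $\cE(p_{y_0})$, where $p_{y_0}(y,\xi)=Mp(y_0+y/M,\xi)=O(\theta_2)$. We obtain
\[
\int_{-1}^1|\langle\cE(p_{y_0})v_{y_0},v_{y_0}\rangle|\,dy_0\gg\eta^2 .
\]
The integrand is bounded, and the set where $\max(|A(y_0)|,|B|)<\eta^5$ has measure $O(\eta^{5/2})$. So there is a set $\mathcal Y\subset[-1,1]$ of measure $\gg\eta^2$ on which the integrand is $\gg\eta^2$ and $\max(|A(y_0)|,|B|)\ge\eta^5$.

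The point of $\Gamma_1\backslash G$ attached to $v_{y_0}$ is $z(y_0)=\Gamma_1m_{x,L}m_{y_0,M}$. By Lemma \ref{lem:cover}(1), there are an interval $J$ of length $\sigma^2$ and a set $\mathcal Y_1\subset\mathcal Y\cap J$ of measure at least $\sigma^2\rho_2^4$ on which $z(y_0)$ lies in a single set $zB_{\rho_2}$. Fix $y_1\in\mathcal Y_1$ and put $v=v_{y_1}$. Write
\[
A(y_1)\xi+B\,\xi(y_1-\varphi'(\xi))^2=\nu F(\xi),\qquad F\in\mathcal F,\quad\eta^5\le\nu\le3,
\]
and put $\theta=\nu\theta_2$. For $y_0\in\mathcal Y_1$, \eqref{eq:p} and \eqref{eq:params} give
\begin{equation}\label{eq:py0}
p_{y_0}=\theta_2\big(\nu F+O(\sigma^2)\big)=\theta\big(F+O(\sigma)\big)\quad\text{near }\cK .
\end{equation}

\subsection{Conclusion}

For $y_0\in\mathcal Y_1$ choose $k=k(y_0)\in B_{O(\rho_2)}$ with $z(y_0)=z(y_1)k$. By Lemma \ref{lem:pieces}(2),
\[
|\langle R(k)^{-1}\cE(p_{y_0})R(k)v,v\rangle|\gg\eta^2 .
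\]
Let $Y$ be the polynomial attached to $k$ and let $q=\chi_0Y(y)\xi$. By Lemma \ref{lem:calculus} we may replace the operator here by $\cE(P_{y_0})$, where $P_{y_0}$ is a long partial sum of $\sum_i(-\ad_q)^ip_{y_0}/i!$. By \eqref{eq:lift} and Taylor's formula,
\[
P_{y_0}=p_{y_0}\circ\tilde k^{-1}+O(h_2\theta_2)\quad\text{near }\cK .
\]
Let $w$ be the bottom row of $k^{-1}$. Then \eqref{eq:py0} gives $P_{y_0}=\theta(F_w+O(\sigma))$ near $\cK$. By Lemma \ref{lem:calculus}(2) we may multiply $P_{y_0}$ by a cutoff, so that $P_{y_0}=O(\theta)$ everywhere.

Now choose $y_0$ uniformly at random from $\mathcal Y_1$. By \eqref{eq:goodx} and \eqref{eq:params}, Lemma \ref{lem:spread} applies to the point $\Gamma_1m_{x,L}$, with $M$ in place of $L$ and $\sigma^2$ in place of $\sigma$. It shows that $k$ lies in any given set $k_0B_{\sigma^2}$ with probability $O(\rho_2^{-4}\sigma^6)$. The elements $k$ for which $w$ lies in a given disc of radius $\sigma$ are covered by $O(\sigma^{-4})$ such sets. Hence Proposition \ref{prop:gap} applies with $K\ll\rho_2^{-4}$ and $T=\nu^NT_0$. It gives
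\[
\eta^{2\cdot4^N}\ll\eta^{-5Nc_1}T_0^{-c_1/2}+\sigma^{1/4}.
\]
This is false for large $X$ if $\delta$ is sufficiently small. Theorem \ref{thm:main} follows. \qed

\section{Proof of Corollaries \ref{cor:power} and \ref{cor:single}}\label{sec:cor}

For Corollary \ref{cor:power}, divide the sum into dyadic ranges $Y<n\le2Y$. On each range apply Theorem \ref{thm:main} with $\varphi(x)=x^\beta$, $t=bY^\beta$ and $\varepsilon<\min(\beta,1-\beta)$.

For Corollary \ref{cor:single}, call the sum $S_1$ and let $V$ be as in Section \ref{sec:proof}. By the Cauchy--Schwarz inequality and Plancherel's formula, the Fourier transform of $V(\xi)e(t\varphi(\xi))$ has $L^1$-norm $O((1+|t|)^{1/2})$. Therefore \eqref{eq:wilton} gives
\[
S_1\ll X^{1/2}(1+|t|)^{1/2}\log X,
\]
which suffices if $|t|\le X^{1-\varepsilon/10}$.

Otherwise put $H=X^{\varepsilon/4}$. For $|r|\le H$ and $n\in I$ we have
\[
t\varphi\left(\frac{n+r}X\right)-t\varphi\left(\frac nX\right)
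=\frac{tr}X\varphi'\left(\frac nX\right)+O(X^{-\varepsilon/2}).
\]
Van der Corput's inequality and the mean square bound for $\lambda_f$ give
\[
|S_1|^2\ll\frac XH\sum_{|r|\le H}
\Bigg|\sum_{n,\,n+r\in I}\lambda_f(n)\overline{\lambda_f(n+r)}\,
e\left(-\frac{tr}X\varphi'\left(\frac nX\right)\right)\Bigg|+X^{2-\varepsilon/2}.
\]
The terms with $|r|\le X^{\varepsilon/5}$ contribute $O(X^{2-\varepsilon/20})$. For the others we have $X^{\varepsilon/10}\le|tr/X|\le X^{1-\varepsilon/10}$. Since $\varphi'$ is not a linear combination of $1$, $x$ and $\sqrt x$, Theorem \ref{thm:main} applies to them. \qed

\section{Estimation of operator averages}\label{sec:gap}

It remains to prove Proposition \ref{prop:gap}. Define functions of $(y,\xi)$ and of finitely many variables in $\mathcal D$ by
\[
\Psi_1=F_w-F_{\tilde w},\qquad
\Psi_{i+1}=\big\{F_w-F_{\tilde w},\ \Psi_i(\mathbf w)-\Psi_i(\tilde{\mathbf w})\big\}.
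\]
At each step $w,\tilde w$ are new variables, and $\mathbf w,\tilde{\mathbf w}$ are two separate copies of the variables of $\Psi_i$.

\begin{lemma}\label{lem:brackets}
Let $F$ be admissible, $N\ge1$, and $z\in(-2,2)\times(0,\infty)$. Then $\Psi_N(z)$ is a nonconstant function of the variables in $\mathcal D$.
\end{lemma}

\begin{proof}
Suppose that it is constant. The constant is zero, as we see by making all the variables equal. For $k$ near the identity, \eqref{eq:lift} gives $F_w\circ\tilde k=F_{wk}$. Hence $\Psi_N(\tilde kz;\mathbf w)=\Psi_N(z;\mathbf wk)=0$ when all the variables are near $(0,1)$. The points $\tilde kz$ fill a neighbourhood of $z$, so $\Psi_N$ vanishes identically by analyticity.

At each step of the recursion, make the variables in $\tilde{\mathbf w}$ equal, so that $\Psi_i(\tilde{\mathbf w})=0$. Then differentiate in the remaining variables $w$ at $(0,1)$. It follows that
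\begin{equation}\label{eq:nil}
\{a_N,\{\cdots\{a_2,a_1\}\cdots\}\}=0
\end{equation}
whenever each $a_i$ is a derivative of $F_w$ in $w$, of positive order, at $w=(0,1)$.

Put $G_1=\xi F'$ and $G_2=2\xi G_1'-G_1$. Admissibility says that $G_1'\not\equiv0$ and $G_2\not\equiv0$. At $w=(0,1)$ we have
\[
\partial_cF_w=2yG_1,\qquad\partial_c\partial_dF_w=2yG_2,\qquad\partial_c^2F_w=2y^2G_2 .
\]
For functions $Q$ and $E$ of $\xi$,
\[
\{y^mQ,\,y^nE\}=y^{m+n-1}(nQ'E-mQE').
\]
Let $n\ge1$ and let $E\not\equiv0$ be analytic. If the brackets of $y^nE$ with $yG_2$ and $y^2G_2$ both vanish, then $G_2E'=0$, so $E$ is constant. In that case the bracket with $yG_1$ is $ny^nG_1'E\not\equiv0$. Thus one of the three brackets is always nonzero, and it has the same form as $y^nE$. Starting from $a_1=2yG_1$ and iterating, we contradict \eqref{eq:nil}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
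We may assume that $\|v\|\le1$. Put $\eta_0=\E\,|\langle\cE(p)v,v\rangle|$.

\smallskip
\emph{Step 1. Differencing.} Choose $\omega$, depending on $(w,p)$, so that $W=\omega\cE(p)$ satisfies $\langle Wv,v\rangle\ge0$. Put $v_0=\E\,W^{-1}v$. Then $\eta_0\le\|v_0\|\le1$, and $v_0$ is localized in $\cK$ by Lemma \ref{lem:calculus}(2). Let $Z=\tilde W^{-1}W$, where $\tilde W$ is an independent copy of $W$. For every $a\in L^2(\R)$,
\begin{equation}\label{eq:key}
|\langle a,v_0\rangle|^2=|\langle\E\,Wa,v\rangle|^2\le\|\E\,Wa\|^2=\E\,\langle Za,a\rangle .
\end{equation}
Define random unitary operators by $Z_1=Z$ and
\[
Z_{i+1}=\big(\tilde Z_i^{-1}Z\tilde Z_i\big)^{-1}\big(Z_i^{-1}ZZ_i\big),
\]
where $Z$, $Z_i$ and $\tilde Z_i$ are independent and $\tilde Z_i$ is a copy of $Z_i$. Put $\eta_i=\E\,\langle Z_iv_0,v_0\rangle$.

Taking $a=v_0$ in \eqref{eq:key} gives $\eta_1\ge\eta_0^4$. Taking $a=Z_iv_0$ and averaging gives
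\[
\eta_i^2\le\E\,|\langle Z_iv_0,v_0\rangle|^2\le\E\,\langle Z_i^{-1}ZZ_iv_0,v_0\rangle .
\]
Another application of the Cauchy--Schwarz inequality yields
\[
\eta_i^4\le\E_Z\big\|\E_{Z_i}Z_i^{-1}ZZ_iv_0\big\|^2=\eta_{i+1}.
\]
Therefore $\eta_0^{4^N}\le\eta_N$.

\smallskip
\emph{Step 2. The symbol of $Z_N$.} The scalars $\omega$ cancel in $Z_i$ for $i\ge2$, so we disregard them. We claim that $Z_i=\cE(P_i)+O(X^{-10})$ with a real symbol $P_i$ satisfying
\begin{equation}\label{eq:Pi}
P_i=O(\theta^i),\qquad P_i=\theta^i\big(\Psi_i+O(\sigma)\big)\quad\text{near }\cK .
\end{equation}
For $i=1$ this follows from Lemma \ref{lem:calculus}(1). For the induction step, let $Q$, $P_i$ and $\tilde P_i$ be the symbols of $Z$, $Z_i$ and $\tilde Z_i$. The word defining $Z_{i+1}$ is trivial if $Q=0$, and also if $P_i=\tilde P_i=0$. So every term of its Baker--Campbell--Hausdorff series involves $Q$ and at least one of $P_i,\tilde P_i$. The term of degree two is $[Q,P_i-\tilde P_i]$, and the remaining terms are $O(\theta^{i+2})$. Since $\theta,h\le\sigma$, this proves \eqref{eq:Pi} for $i+1$.

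Put $b=P_N/h=O(T)$. Each seminorm of $e(sb)$, for $0\le s\le1$, is $T^{O(1)}$. By \eqref{eq:CV} and \eqref{eq:moyal},
\[
\frac d{ds}\Op(e(sb))=2\pi i\Op(b)\Op(e(sb))+O(hT^{O(1)}).
\]
Hence $\cE(P_N)=\Op(e(b))+O(hT^{O(1)})$.

Choose $\chi_1\in C_c^\infty((-3/2,3/2)\times(1/4,4))$ equal to $1$ near $\cK$ and supported where \eqref{eq:Pi} holds. Then $v_0-\Op(\chi_1)v_0$ is negligible. Applying \eqref{eq:CV} to the symbol $\chi_1\,\E\,e(b)$, we obtain
\begin{equation}\label{eq:etaN}
\eta_N\ll\sup_z\big|\E\,e(T\Psi_N(z))\big|+T^{O(1)}\sigma^{1/2},
\end{equation}
where $z$ runs over $[-3/2,3/2]\times[1/4,4]$ and the exponent of $T$ is absolute.

\smallskip
\emph{Step 3. Cancellation.} Add to each variable $w$ an independent vector that is uniformly distributed in the disc of radius $\sigma$. This changes the expectation in \eqref{eq:etaN} by $O(T\sigma)$. The new variables have density at most $K\psi$, where $\psi\in C_c^\infty(\mathcal D)$ is a fixed nonnegative function.

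By the definition of $\Psi_N$, the expectation can be written in either of the forms
\[
\E_{w,\tilde w}\big|\E_{\mathbf w}\,e\big(T\{F_w-F_{\tilde w},\Psi_{N-1}(\mathbf w)\}(z)\big)\big|^2
\]
and
\[
\E_{\mathbf w,\tilde{\mathbf w}}\big|\E_w\,e\big(T\{F_w,\Psi_{N-1}(\mathbf w)-\Psi_{N-1}(\tilde{\mathbf w})\}(z)\big)\big|^2 .
\]
The first form shows that it increases when the density of $w,\tilde w$ is replaced by $K\psi$. The second then shows the same for the densities of $\mathbf w,\tilde{\mathbf w}$. So it is at most
\begin{equation}\label{eq:integral}
K^{n}\int_{\mathcal D^{n}}e\big(T\Psi_N(z;w_1,\ldots,w_n)\big)\prod_{i=1}^n\psi(w_i)\,dw_i,
\end{equation}
where the number $n$ of variables depends only on $N$.

By Lemma \ref{lem:brackets} and analyticity, at every point of $\mathcal D^n$ some derivative of the phase of positive order is nonzero. The parameters $z$ and $F$ lie in compact sets. Hence a finite partition of unity reduces \eqref{eq:integral} to integrals on whose support one derivative of the phase, of bounded positive order, is bounded away from zero. The van der Corput lemma in several variables \cite[Chapter VIII, Proposition 5]{St} bounds each of these by $O(T^{-1/j})$, where $j$ is the order of that derivative. Thus \eqref{eq:integral} is $O(K^nT^{-c_1})$ with $c_1=c_1(N,\mathcal F)>0$. Together with \eqref{eq:etaN} and Step 1, this proves the proposition.
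\end{proof}

\end{document}
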